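\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\arank}{arank}
\DeclareMathOperator{\prank}{prank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\id}{id}

\title{Polynomial bounds for Global Hypercontractivity on Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Say that a function on a tensor product of $d$ vector spaces over $\F_q$ has degree at most $r$ if its Fourier transform is supported on multilinear forms of analytic rank at most $r$. We prove a hypercontractive inequality for global functions of degree at most $r$, and a level inequality with an almost optimal exponent. For fixed $d$, the constants have the form $q^{\mathrm{poly}(r)}$, uniformly in the field and in the dimensions. This extends to every order the inequalities for matrices due to Ellis, Kindler and Lifshitz.

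Both results come from a structure theorem. If adding a random pure tensor keeps a point inside a set $A$ with probability at least $q^{-r}$, then $A$ has density at least $q^{-\mathrm{poly}(r)}$ in an affine subspace obtained by fixing $O(r)$ contractions. This is a quantitative form of a conjecture of Gowers and Janzer. Our proof also yields the Khot--Minzer--Safra theorem (when $d=2$) and the polynomial bound for the partition rank due to Janzer and Mili\'cevi\'c (when $A$ is a subspace).
\end{abstract}

\section{Introduction}

\subsection{Hypercontractivity and analytic rank}

By Bonami's lemma \cite{bonami}, a function of low degree on the discrete cube cannot be concentrated on a small set. On many other spaces this is false, but it becomes true for \emph{global} functions, which are those that are not concentrated on certain explicit subsets. Inequalities of this type were developed for product spaces by Keevash, Lifshitz, Long and Minzer \cite{KLLM}. For matrices they are closely tied to the proof of the 2-to-2 Games Theorem \cite{KMS,EKL}. Here we study tensors of arbitrary order.

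Let $\F$ be a field with $q$ elements, let $d\geq 2$ and let $V_1,\dots,V_d$ be finite dimensional vector spaces over $\F$. For $I\subset[d]$ put $V_I=\bigotimes_{i\in I}V_i$ and $B_I=\prod_{i\in I}V_i$, and write $G=V_{[d]}$ and $B=B_{[d]}$. We use the same letter for a tuple $b\in B_I$ and for the pure tensor $\bigotimes_{i\in I}b_i$. Fix a nontrivial additive character $\chi$ of $\F$. The dual space $G^*$ consists of the $d$-linear forms on $B$, and every $f:G\to\C$ has an expansion $f(x)=\sum_{T\in G^*}\hat f(T)\chi(T(x))$. To measure degree, we use the analytic rank of Gowers and Wolf \cite{GW}.

\begin{definition}
The \emph{bias} of a multilinear form $T$ is $\bias(T)=\E_b\,\chi(T(b))$, and its \emph{analytic rank} is $\arank(T)=-\log_q\bias(T)$. A function $f:G\to\C$ has \emph{degree at most $r$} if $\hat f(T)=0$ whenever $\arank(T)>r$.
\end{definition}

For $d=2$ the analytic rank is the rank of a matrix. The relevant explicit subsets were introduced by Gowers and Janzer \cite{GJ}.

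\begin{definition}
A subset of $G$ is \emph{$k$-simple} if it is a translate of $\bigcap_{\emptyset\neq I\subset[d]}(H_I\otimes V_{I^c})$, where each $H_I\subset V_I$ is a subspace of codimension at most $k$. A set $A\subset G$ is \emph{$(k,\epsilon)$-global} if $|A\cap S|\leq\epsilon|S|$ for every $k$-simple set $S$.
\end{definition}

\begin{remark}
If $\emptyset\neq I\subsetneq[d]$ and $H_I$ is a hyperplane, then the indicator function of $H_I\otimes V_{I^c}$ has degree at most 1, while its density can be arbitrarily small. So a hypercontractive inequality has to take these sets into account.
\end{remark}

For $d=2$, Ellis, Kindler and Lifshitz \cite{EKL} bounded the fourth moment of a global function of degree $r$, with a constant $q^{O(r^2)}$. Evra, Kindler and Lifshitz \cite{EvKL} extended this to higher moments. These proofs use inclusion-exclusion over the row and column spaces of a matrix. It is not clear what should replace these spaces when $d\geq3$, since the factors in a decomposition such as $u(x)M(y,z)+v(y)M'(x,z)$ are far from unique. We obtain the following for every $d$ by a different method. In all the theorems below, $C$ denotes a constant depending only on $d$.

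\begin{theorem}\label{bonami}
Let $r\geq1$, let $m\geq2$ be an integer and let $f:G\to\C$ have degree at most $r$. Suppose that $\E_{x\in S}|f(x)|^2\leq\Gamma$ for every $Cmr$-simple set $S$. Then
$$\E|f|^{2m}\leq q^{(mr)^C}\,\Gamma^{m-1}\,\E|f|^2.$$
\end{theorem}

Our second result is a level inequality. Its exponent $1-\gamma$ cannot be replaced by a number larger than 1, as a random set shows.

\begin{theorem}\label{level}
Let $r\geq1$, $0<\gamma\leq1$ and $\epsilon>0$, and let $A\subset G$ be $(Cr/\gamma,\epsilon)$-global. Then
$$\sum_{T:\,\arank(T)\leq r}|\widehat{1_A}(T)|^2\leq q^{(2r/\gamma)^C}\,\epsilon^{1-\gamma}\,\frac{|A|}{|G|}.$$
\end{theorem}

Let $N$ be the operator given by $Nf(x)=\E_{b\in B}f(x+b)$. Its eigenvalue on the character $\chi\circ T$ is $\bias(T)$. We also write $1_A$ for the operator of multiplication by $1_A$, and $\|\cdot\|$ for the $\ell^2$ norm and the associated operator norm. The next theorem says that global sets expand almost perfectly.

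\begin{theorem}\label{expansion}
Let $r\geq1$ and let $A\subset G$ be $(Cr,q^{-(2r)^C})$-global. Then $\|1_AN1_A\|\leq q^{-r}$. In particular, if $A$ is non-empty, then $\Prob_{x\in A,b\in B}[x+b\in A]\leq q^{-r}$.
\end{theorem}

We first derive the other two theorems from this one. Let $D_r$ be the orthogonal projection onto the functions of degree at most $r$.

\smallskip

\emph{Proof of Theorem \ref{bonami}.} Let $(k,\epsilon_0)$ be the parameters in Theorem \ref{expansion} with $2mr$ in place of $r$. We may assume that the hypothesis on $f$ covers all $k$-simple sets. By Markov's inequality, $A=\{x:|f(x)|^2>\Gamma/\epsilon_0\}$ is $(k,\epsilon_0)$-global. Since $q^{mr}N-D_{mr}$ is positive semidefinite,
$$\|1_AD_{mr}\|^2=\|1_AD_{mr}1_A\|\leq q^{mr}\|1_AN1_A\|\leq 1/2.$$
The analytic rank is subadditive \cite{lovett}, so $f^m$ has degree at most $mr$. Hence at least half of the mass of $|f|^{2m}$ lies outside $A$, which gives $\E|f|^{2m}\leq2(\Gamma/\epsilon_0)^{m-1}\E|f|^2$. \qed

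\smallskip

\emph{Proof of Theorem \ref{level}.} Put $n=\lceil(4q^{2r})^{1/\gamma}\rceil\leq q^{5r/\gamma}$, and let $(k,\epsilon_0)$ be the parameters in Theorem \ref{expansion} with $3r/\gamma$ in place of $r$. Let $\Lambda(\epsilon)$ be the maximum of $\|1_AD_r\|^2$ over all $(k,\epsilon)$-global sets $A$. We claim that
\begin{equation}\label{recursion}
\Lambda(\epsilon)\leq n^{\gamma-1}\Lambda(n\epsilon)\qquad\text{if }n\epsilon\leq\epsilon_0.
\end{equation}
As $\Lambda\leq1$, iterating this gives $\Lambda(\epsilon)\leq(n\epsilon/\epsilon_0)^{1-\gamma}$ for all $\epsilon>0$. The sum in the theorem is at most $\Lambda(\epsilon)|A|/|G|$, so this suffices.

Let $A$ be $(k,\epsilon)$-global and let $f$ have degree at most $r$. Then $f=Nh$, where $h$ has degree at most $r$ and $\|h\|\leq q^r\|f\|$. Choose $b^1,\dots,b^n\in B$ independently at random and let $A'=\bigcup_j(A+b^j)$. This set is $(k,n\epsilon)$-global, so $\|1_{A'}h\|^2\leq\Lambda(n\epsilon)\|h\|^2$. The expected mass of $|h|^2$ added by the $j$th translate is non-increasing in $j$. Therefore, for some choice of the $b^j$,
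$$\|1_AN(1_{G\setminus A'}h)\|^2\leq\E_b\|1_{(A+b)\setminus A'}h\|^2\leq n^{-1}\Lambda(n\epsilon)\|h\|^2.$$
Moreover, $\|1_AN1_{A'}\|\leq\|1_AN1_A\|^{1/2}\|1_{A'}N1_{A'}\|^{1/2}\leq n^{-1/2}$, so the same bound holds for $\|1_AN(1_{A'}h)\|^2$. Thus $\|1_Af\|^2\leq4q^{2r}n^{-1}\Lambda(n\epsilon)\|f\|^2$, and (\ref{recursion}) follows. \qed

\subsection{Closed sets and partition rank}

\begin{definition}
A non-empty set $A\subset G$ is \emph{$\delta$-closed} if $\Prob_{x\in A,b\in B}[x+b\in A]\geq\delta$.
\end{definition}

For matrices over $\F_2$, the theorem of Khot, Minzer and Safra \cite{KMS} shows that a $\delta$-closed set has density at least $\rho(\delta)>0$ in some $k(\delta)$-simple set. In \cite{EKL} this was proved over every finite field, with $k=O(r)$ and $\rho=q^{-O(r^2)}$ when $\delta=q^{-r}$. Barak, Kothari and Steurer \cite{BKS} proposed studying the same problem for tensors, in the language of shortcode graphs. Gowers and Janzer \cite{GJ} conjectured that the qualitative statement holds over $\F_2$ for every $d$, and proved a special case.

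Even for subspaces the problem is a substantial one. The \emph{partition rank} $\prank(T)$, defined by Naslund \cite{naslund}, is the least number of terms needed to write $T$ as a sum of products of two multilinear forms in complementary non-empty sets of variables. If $T$ is a $(d+1)$-linear form, then the subspace $\{x\in G:T(x,\cdot)=0\}$ is $\bias(T)$-closed. If this subspace has density at least $q^{-k}$ in a $k$-simple set, then it contains a $2k$-simple subspace, and so $\prank(T)\leq2^{d+1}k$. Thus the subspace case already requires a bound for the partition rank in terms of the analytic rank. Polynomial bounds were found by Janzer \cite{janzer} and Mili\'cevi\'c \cite{milicevic}. After work of Cohen and Moshkovitz \cite{CM} and Moshkovitz and Zhu \cite{MZ}, Chen and Ye \cite[Theorem 1.1]{CY} recently showed that over every finite field
\begin{equation}\label{chenye}
\prank(T)=O(\arank(T)),
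\end{equation}
with an implied constant depending only on the order of $T$.

Our main theorem gives polynomial bounds for arbitrary sets. It shows in addition that the simple set can be taken to be almost as closed as $A$.

\begin{theorem}\label{main}
Let $r\geq1$ and $\delta>q^{-r}$, let $A\subset G$ be $\delta$-closed, and put $k=(2r)^C$. Then there is a $k$-simple set $S$ which is $(\delta-q^{-r})$-closed and satisfies $|A\cap S|\geq q^{-k}|S|$.
\end{theorem}

In particular, the conjecture of Gowers and Janzer holds with $k$ and $\log(1/\rho)$ polynomial in $\log(1/\delta)$. The bounds do not depend on the field, so for fixed $r$ the density is polynomial in $1/q$. We have not optimised $C$, and for $d=2$ the exponent in \cite{EKL} is better than ours. We do not know whether the density can be taken to be $q^{-O(r)}$.

\smallskip

\emph{Proof of Theorem \ref{expansion}.} Put $s=2r+2$ and suppose that some $A'\subset A$ is $q^{-s}$-closed. By Theorem \ref{main} with $s+1$ in place of $r$, the set $A'$ has density at least $q^{-(2r)^{O(1)}}$ in a coset of a subspace $Z$ with $\Prob_b[b\in Z]\geq q^{-s-1}$. This probability is the bias of the $(d+1)$-linear form $(b,T)\mapsto T(b)$ on $B\times Z^\perp$. By (\ref{chenye}), that form is a sum of $O(r)$ products $M(b_I)M'(b_{I^c},T)$ with $\emptyset\neq I\subset[d]$. Let $H_I$ be the common kernel of the factors $M$ with index set $I$. Then $Z$ contains the $O(r)$-simple subspace $\bigcap_I(H_I\otimes V_{I^c})$. By averaging, $A'$ has density at least $q^{-(2r)^{O(1)}}$ in one of its cosets. This is a contradiction if $C$ is large.

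So every non-empty $A'\subset A$ contains a point $x$ with $N1_{A'}(x)<q^{-s}$. Order $A$ by removing such points one at a time, and write the matrix of $1_AN1_A$ as $L+L^{\mathsf T}$ with $L$ upper triangular. The entries of $L$ are non-negative, its row sums are at most $q^{-s}$ and its column sums are at most 1. By Schur's test, $\|1_AN1_A\|\leq2q^{-s/2}\leq q^{-r}$. \qed

\smallskip

This is our only use of (\ref{chenye}). Without it, Theorems \ref{bonami}--\ref{expansion} still hold with polynomial rather than linear simplicity parameters. The proof of Theorem \ref{main} uses no result about the partition rank.

\section{The proof of Theorem \ref{main}}

\subsection{Notation and preliminaries}

From now on, implied constants depend only on $d$, and $K$ denotes a parameter which is sufficiently large in terms of $d$. Logarithms and entropies are taken to base $q$, and inner products are with respect to the counting measure. For a tuple $b$, we write $b_J$ for its restriction to $J$. We set $V_\emptyset=\F$, and the empty tuple represents $1\in\F$.

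Two elementary facts will be used repeatedly.
\begin{enumerate}[label=(F\arabic*)]
\item A non-zero map on $B_I$ which is additive in each variable is non-zero on a proportion at least $2^{-|I|}$ of $B_I$. For a multilinear form, the proportion is at least $(1-1/q)^{|I|}$.
\item If $c^0,\dots,c^s$ are independent uniform elements of a finite $\F$-vector space, then the probability that $c^0+\spn(c^1,\dots,c^s)$ misses a given set of density $\rho$ is at most $q^{-s}/\rho$.
\end{enumerate}
The first follows by induction on $|I|$. The second follows from Chebyshev's inequality, since the $q^s$ points $c^0+\sum_j\lambda_jc^j$ are uniform and pairwise independent.

A \emph{walk} is an operator $Pf(x)=\E f(x+\xi)$, where $\xi$ is a random element of $G$, whose eigenvalues $\E\,\chi(T(\xi))$ are all real and non-negative. Its matrix $P(x,x')$ is symmetric, stochastic and positive semidefinite. Walks commute, and products and averages of walks are walks. We write $P\succeq P'$ if $P-P'$ is positive semidefinite. Note that $P\succeq PP'$ for any two walks. For a subspace $Z\subset G$, let $Q_Z$ be the walk in which $\xi$ is uniform on $Z$. It is the orthogonal projection onto the $Z$-invariant functions.

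For $J\subsetneq[d]$ and $w\in V_J$, let $N_w$ be the walk in which $\xi=w\otimes b$, with $b$ uniform in $B_{J^c}$. Its eigenvalues are the numbers $\bias(T(w,\cdot))$. Lovett \cite[Theorem 1.5]{lovett} proved that $\bias(T+T')\geq\bias(T)\bias(T')$ for multilinear forms on the same spaces. Hence
\begin{equation}\label{domination}
N_w\succeq N_{w_1}\cdots N_{w_s}\qquad\text{whenever }w\in\spn(w_1,\dots,w_s).
\end{equation}

For $x\in A\subset G$, the \emph{cost} of a walk $P$ at $x$ is
$$\ell_A(x,P)=-\log P1_A(x).$$
We abbreviate $\ell_A(x,N_w)$ to $\ell_A(x,w)$. The next three lemmas show that at most points $x$, the map $w\mapsto\ell_A(x,w)$ behaves roughly like a seminorm.

\begin{lemma}\label{prune}
Let $P,P_1,\dots,P_s$ be walks with $P\succeq P_1\cdots P_s$. Let $E\subset A$ satisfy $|E|\geq q^{-K}|A|>0$, and suppose that $\ell_A(x,P_j)\leq K$ for all $x\in E$ and all $j$. Then $\langle1_E,P1_E\rangle\geq q^{-6s^2K}|E|$.
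\end{lemma}

\begin{proof}
For every $F\subset E$, the Cauchy--Schwarz inequality for $P_j$ gives
$$\langle1_F,P_j1_F\rangle\geq\frac{\langle1_F,P_j1_A\rangle^2}{\langle1_A,P_j1_A\rangle}\geq q^{-3K}\frac{|F|^2}{|E|}.$$
Put $\tau=q^{-3K}/4s$. Starting from $E'=E$, repeatedly delete from $E'$ a point $x$ with $P_j1_{E'}(x)<\tau$ for some $j$, and place it in a set $F_j$. Charging each pair of points of $F_j$ to the one deleted first, we get $\langle1_{F_j},P_j1_{F_j}\rangle\leq2\tau|F_j|$. So $|F_j|\leq|E|/2s$. The process therefore ends with $|E'|\geq|E|/2$ and $P_j1_{E'}\geq\tau1_{E'}$ for every $j$. It follows that
$$\langle1_E,P1_E\rangle\geq\langle1_E,P_1\cdots P_s1_E\rangle\geq\tau^s|E|/2\geq q^{-6s^2K}|E|.$$
\end{proof}

\begin{lemma}\label{product}
Let $P,P_1,\dots,P_s$ be walks with $P\succeq P_1\cdots P_s$. For all but at most $q^{-K}|A|$ points $x\in A$, if $\ell_A(x,P_j)\leq K$ for all $j$, then $\ell_A(x,P)\leq6s^2K$.
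\end{lemma}

\begin{proof}
On the set $E$ of exceptional points, we have $P1_E\leq P1_A<q^{-6s^2K}$. Now use Lemma \ref{prune}.
\end{proof}

Let $J\subsetneq[d]$ and let $W\subset V_J$ be a subspace. Call $x\in A$ \emph{$(W,K)$-regular} if every $w$ in the span of $\{w'\in W:\ell_A(x,w')\leq K\}$ has $\ell_A(x,w)\leq K^5$.

\begin{lemma}\label{regular}
If $\dim W\leq K$, then all but at most $q^{-K}|A|$ points of $A$ are $(W,K)$-regular.
\end{lemma}

\begin{proof}
Put $s=\lfloor K\rfloor$. There are at most $q^{2K^2}$ tuples $(w,w_1,\dots,w_s)$ in $W$ with $w\in\spn(w_1,\dots,w_s)$. Apply (\ref{domination}) and Lemma \ref{product} to each of them, with $3K^2$ in place of $K$, and note that $18K^4\leq K^5$.
\end{proof}

If most pure tensors have low cost, then the usual self-correction argument extends this to each individual pure tensor.

\begin{lemma}\label{correct}
Let $J\subsetneq[d]$, and let $A_0\subset A$ satisfy $|A_0|\geq q^{-K}|A|>0$. Suppose that $\Prob_{b\in B_J}[\ell_A(x,b)>K]\leq2^{-d-1}$ for every $x\in A_0$. Then for every $b\in B_J$ and $u\geq0$, all but at most $q^{-u}|A_0|$ points $x\in A_0$ satisfy
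$$\ell_A(x,b)\leq\ell_{A_0}(x,b)\leq C_0(K+u),\qquad\text{where }C_0=12\cdot4^d.$$
\end{lemma}

\begin{proof}
The first inequality is trivial. Let $E$ be the set where the second fails, and suppose that $|E|>q^{-u}|A_0|$. For a random $c\in B_J$, each of the tuples $(c_i+\epsilon_ib_i)_{i\in J}$ with $\epsilon\in\{0,1\}^J$ is uniform, and $b$ lies in the span of the corresponding tensors. So we can choose $c$ such that all these tensors have cost at most $K$ on a set $E'\subset E$ with $|E'|\geq|E|/2$. By (\ref{domination}) and Lemma \ref{prune}, some $x\in E'$ has $\ell_{E'}(x,b)\leq6\cdot4^d(K+u+1)$. This contradicts $x\in E$.
\end{proof}

We also need the standard test for multilinearity, whose proof we include. When a coordinate $i$ has been specified, $b[v]$ denotes the tuple $b$ with $b_i$ replaced by $v$.

\begin{lemma}\label{test}
Let $\emptyset\neq I\subset[d]$ and let $\phi$ be a map from $B_I$ to a finite $\F$-vector space. Suppose that for every $i\in I$ and $\lambda\in\F\setminus\{0\}$, each of the identities
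$$\phi(b[b_i+v])=\phi(b)+\phi(b[v]),\qquad\phi(b[\lambda b_i])=\lambda\phi(b)$$
fails with probability at most $\epsilon$, for uniform $b\in B_I$ and $v\in V_i$. Then $\phi$ agrees with a multilinear map outside a set of density $O(\epsilon)$.
\end{lemma}

\begin{proof}
We first use induction on $|I|$ to find a map $\psi$ which is additive in each variable and agrees with $\phi$ outside a set of density $O(\epsilon)$. This needs only the first identity. The case $|I|=1$ is the homomorphism test of Blum, Luby and Rubinfeld \cite{BLR}, which holds with an absolute constant for all finite abelian groups.

For $|I|>1$, fix $i\in I$ and apply the induction hypothesis to each slice $\phi(v,\cdot)$ with $v\in V_i$. We get multi-additive maps $M_v$ with $\Prob_{v,b'}[M_v(b')\neq\phi(v,b')]=O(\epsilon)$. By (F1), $M_{v+v'}=M_v+M_{v'}$ holds with probability $1-O(\epsilon)$. Applying the homomorphism test to $v\mapsto M_v$ gives $\psi$.

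Finally, $\psi(b[\lambda b_i])-\lambda\psi(b)$ is multi-additive and is non-zero with probability $O(\epsilon)$. We may assume that $\epsilon$ is small, so by (F1) this map vanishes.
\end{proof}

\subsection{The main lemma and its consequences}

Throughout, $\cJ$ is a family of proper subsets of $[d]$ which contains $\emptyset$ and is closed under taking subsets.

\begin{definition}
A pair $(A_0,A)$ of non-empty sets $A_0\subset A\subset G$ is \emph{$(\cJ,K)$-good} if $|A_0|\geq q^{-K}|A|$ and
$$\Prob_{b\in B_J}[\ell_A(x,b)>K]\leq2^{-d-1}\qquad\text{for all }x\in A_0\text{ and }J\in\cJ.$$
For $x\in A$, we write $R_A(x,K)$ for the set of $b\in B$ such that $\ell_A(x,b_J)\leq K$ for every $J\subsetneq[d]$.
\end{definition}

A closed set gives a good pair with $\cJ=\{\emptyset\}$. The following lemma, which is the heart of the paper, adds one set to $\cJ$. The sets $R_A(x,K)$ are there only to control how closed the final simple set is.

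\begin{lemma}\label{mainlemma}
Let $(A_0,A)$ be $(\cJ,K)$-good. Let $I\subsetneq[d]$ be such that $I\notin\cJ$ but all proper subsets of $I$ are in $\cJ$. Then there exist a number $K'$ with $K\leq K'\leq K^{O(1)}$, a linear map $\pi:V_I\to V_I$ of rank at most $K'$, a point $z\in G$ and a $(\cJ\cup\{I\},K')$-good pair $(A_0',A')$ with the following properties, where $\Pi=(\id-\pi)\otimes\id:G\to G$.
\begin{enumerate}[label=(\arabic*)]
\item $z+\Pi A'\subset A$ and $z+\Pi A_0'\subset A_0$.
\item For every $x\in A_0'$, all but at most $q^{-K}|B|$ elements $b\in R_A(z+\Pi x,K)$ satisfy both $\pi b_I=0$ and $b\in R_{A'}(x,K')$.
\end{enumerate}
\end{lemma}

When there are no more sets to add, an entropy argument takes over.

\begin{lemma}\label{dense}
If $(A_0,A)$ is $(\cJ,K)$-good and $\cJ$ contains all proper subsets of $[d]$, then $|A|\geq q^{-K^{O(1)}}|G|$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $A_0$. For a subspace $Z$, let $\xi_Z$ be uniform on $Z$ and independent of $X$. Writing $H$ for the Shannon entropy, put
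$$h(Z)=H(X+\xi_Z)-H(X)=\E_{x\in A_0}\ell_{A_0}(x,Q_Z),\qquad h(Z'|Z)=h(Z+Z')-h(Z).$$
The function $h$ is increasing. For independent random variables we have the well-known inequality $H(X+\xi+\xi')-H(X+\xi)\leq H(X+\xi')-H(X)$ (see \cite{KV}), so $h(Z'|Z)$ is decreasing in $Z$. Consequently,
\begin{equation}\label{triangle}
h(Z''|Z)\leq h(Z''|Z')+h(Z'|Z).
\end{equation}

If $b\in B_{[d]\setminus\{i\}}$, then $N_b=Q_{V_i\otimes b}$, so Lemma \ref{correct} gives $h(V_i\otimes b)\leq L$, where $L=C_0(K+2)$. Hence $h(V_i\otimes W)\leq nL$ whenever $W\subset V_{[d]\setminus\{i\}}$ is spanned by $n$ pure tensors. Let $v,y^1,\dots,y^t\in V_i$ be independent and uniform, and let $Y_i=\spn(y^1,\dots,y^t)$. The expected increments of $h(\spn(y^1,\dots,y^j)\otimes W)$ are non-increasing in $j$ and have sum at most $nL$. Therefore
\begin{equation}\label{increment}
\E\,h(v\otimes W\,|\,Y_i\otimes W)\leq nL/t.
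\end{equation}

Choose $c=c(d)>0$ such that $1-(1-1/q)^d\leq q^{-2c}$ for all $q\geq2$. Define $t_d,\dots,t_1$ in turn by $t_i=\lceil dL/c\rceil t_{i+1}\cdots t_d$. Let $Y_i$ be spanned by $t_i$ random vectors of $V_i$, let $b\in B$ be random, and put
$$Z_i=\F b_1\otimes\dots\otimes\F b_i\otimes Y_{i+1}\otimes\dots\otimes Y_d.$$
By (\ref{increment}), $\E\,h(Z_i|Z_{i-1})\leq c/d$ for each $i$. By (\ref{triangle}), we can therefore fix $Y=Z_0$, of dimension $K^{O(1)}$, such that $\E_b\,h(\F b|Y)\leq c$.

Let $p$ be the probability mass function of $X+\xi_Y$ and let $g=\sqrt p$. The function $g_b=\sqrt{Q_{\F b}p}$ is an $\F b$-invariant unit vector. Since $\sum_xp(x)\log\big(p(x)/Q_{\F b}p(x)\big)=h(\F b|Y)$, Jensen's inequality gives
$$\|Q_{\F b}g\|\geq\langle g,g_b\rangle\geq q^{-h(\F b|Y)/2}.$$
Hence $\E_b\|Q_{\F b}g\|^2\geq q^{-c}$. On the other hand, the eigenvalue of $\E_bQ_{\F b}$ at $T\neq0$ is $\Prob_b[T(b)=0]$, which is at most $q^{-2c}$ by (F1). As $g$ is supported on $A_0+Y$, we conclude that
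$$q^{-c}-q^{-2c}\leq\|Q_Gg\|^2\leq\frac{|A_0+Y|}{|G|}\leq\frac{|A||Y|}{|G|}.$$
The left-hand side is at least $q^{-c}(1-2^{-c})\geq q^{-O(1)}$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Lemma \ref{mainlemma}]
Put $\eta=q^{-r}$, and let $K=O(r)$ be large enough that $2^dq^{-K}\leq\eta/4$. Choose $x\in A$ and $b\in B$ at random. Conditionally on $x$ and $b_J$, the probability that $x+b\in A$ is $q^{-\ell_A(x,b_J)}$. Hence
$$\Prob[x+b\in A\text{ and }b\notin R_A(x,K)]\leq2^dq^{-K}\leq\eta/4,$$
and the average density of $R_A(x,K)$ is at least $\delta-\eta/4$. Let $A_0$ consist of the points $x\in A$ for which this density is at least $\delta-\eta/2$. Then $|A_0|\geq\eta|A|/4$. As $R_A(x,K)$ is non-empty for $x\in A_0$, the pair $(A_0,A)$ is $(\{\emptyset\},K)$-good.

Apply Lemma \ref{mainlemma} to each non-empty $I\subsetneq[d]$ in turn, in order of increasing size, and call the resulting maps $\pi_I$. Let $(A_0^*,A^*)$ be the final pair. By (1), we have $z+\Phi A^*\subset A$ for some $z\in G$, where $\Phi$ is the composition of the maps $(\id-\pi_I)\otimes\id$. Lemma \ref{dense} shows that $A^*$ has density at least $q^{-K^{O(1)}}$ in $G$. So $A$ has at least this density in $z+\im\Phi$.

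The subspace $Z=\bigcap_I(\ker\pi_I\otimes V_{I^c})$ is $K^{O(1)}$-simple. Since $\Phi$ is the identity on $Z$, we have $Z\subset\im\Phi$. By averaging, $A$ has density at least $q^{-K^{O(1)}}$ in some coset $S$ of $Z$.

Finally, take any point of $A_0^*$ and follow it back through (1) to a point $x\in A_0$. By (2), all but at most $2^dq^{-K}|B|$ elements of $R_A(x,K)$ lie in $Z$. Thus $\Prob_b[b\in Z]\geq\delta-\eta$, which means that $S$ is $(\delta-\eta)$-closed.
\end{proof}

\subsection{An overview of the proof of Lemma \ref{mainlemma}}

Take $d=2$ and $I=\{1\}$, and call a vector \emph{cheap} if its cost is $K^{O(1)}$. The cost of $v\in V_1$ at $x$ measures the density of $A$ in $x+v\otimes V_2$. A good example to keep in mind is a union of far apart translates of subspaces $H\otimes V_2$, with many different $H$ of small codimension. Here we need to recover $H$ from the costs at $x$, and then pass to a part of $A$ on which $H$ is constant.

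At a typical point $x$ the cheap vectors form a dense set, so a random subspace $Y$ of polynomial dimension complements them. This gives a linear map $\pi_x:V_1\to Y$ such that $v-\pi_xv$ is cheap at $x$ for most $v$ (Lemma \ref{local}).

The main difficulty is that $\pi_x$ depends on $x$. There are unboundedly many possible maps, so we cannot simply take the most popular one. Instead, we apply the pigeonhole principle to the \emph{image} of $\pi_x-\pi_{x'}$, for neighbouring points $x$ and $x'$. This is one of only $q^{K^{O(1)}}$ subspaces of $Y$. If $U$ is a popular value, we split $A$ into classes according to $\pi_x$ modulo $U$. A vector that is cheap at $x'$ is usually cheap at its neighbour $x$. So both $v-\pi_xv$ and $v-\pi_{x'}v$ are cheap at $x$, and hence so is all of $U$ (Lemma \ref{cheap}). Within a class, a single map $\pi$ can then replace all the $\pi_x$.

There is a catch: costs must now be measured inside a class, and the splitting may destroy all but a tiny fraction of the edges. We deal with this by defining neighbours through the product of the walks $N_w$ over a large random sample of cheap $w$. If a class retains a tiny fraction of these edges at $x$, then every $w$ in the sample stays cheap at $x$, and therefore so does almost every cheap $w$ (Lemma \ref{glue}).

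For $d\geq3$ there is one more point. Restricting $b$ to the variety $\pi b_I=0$ would destroy the product structure needed for the later sets $I$. We therefore pull $A$ back by $\Pi$. This changes each subspace $V_i\otimes b'$ with $i\in I$ only by a space of small dimension, so the earlier steps are not undone. Treating the index sets in an order compatible with inclusion follows \cite{janzer}, and projections are used to eliminate multilinear equations, in a different way, in \cite{CY}.

\subsection{Construction of the local linear maps}

For the rest of the paper we assume the hypotheses of Lemma \ref{mainlemma}.

\begin{lemma}\label{local}
There exist $K\leq K_1\leq K^{O(1)}$, a subspace $Y\subset V_I$ of dimension at most $K_1$, a set $A_1\subset A_0$ with $|A_1|\geq|A_0|/2$, and linear maps $\pi_x:V_I\to Y$ for $x\in A_1$ with the following property. For every $x\in A_1$, all $b\in B$ outside a set of density $q^{-2K}$ satisfy
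\begin{enumerate}[label=(\roman*)]
\item $\ell_A(x,b_J)\leq K_1$ for all $J\in\cJ$;
\item $\ell_A(x,b_I-\pi_xb_I)\leq K_1$;
\item if $\ell_A(x,b_I)\leq K$, then $\pi_xb_I=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Relabel the coordinates so that $I=[m]$. Put $L=5C_0K+1$, $t=\lceil K^2\rceil$ and $M=(t+2)^m\geq L$. Choose $x\in A_0$, $b\in B$, $b'\in B_I$ and $y_i^1,\dots,y_i^t\in V_i$ for $i\in I$, all uniformly and independently. Set
$$Y_i=\spn(y_i^1,\dots,y_i^t),\qquad Y=\bigotimes_{i\in I}Y_i,\qquad W=\bigotimes_{i\in I}(Y_i+\F b_i+\F b_i').$$
We claim that the following hold with probability $1-O(q^{-3K})$.
\begin{enumerate}[label=(\alph*)]
\item $\ell_A(x,b_J)\leq L$ for all $J\in\cJ$.
\item $x$ is $(W,M)$-regular, $(W,M^5)$-regular and $(W,M^{25})$-regular.
\item $\ell_A(x,b_I-y)\leq M^5$ for some $y\in Y$.
\end{enumerate}
For (a) and (b), this follows from Lemmas \ref{correct} and \ref{regular}.

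For (c), consider the at most $mt^m$ tuples
$$e=(b_1,\dots,b_{j-1},y_{j+1}^{a_{j+1}},\dots,y_m^{a_m})\in B_{I\setminus\{j\}},$$
where $j\in I$ and $a_{j+1},\dots,a_m\in[t]$. As $I\setminus\{j\}\in\cJ$, Lemma \ref{correct} gives $\ell_A(x,e)\leq L-1$ with probability at least $1-q^{-4K}$. Since $N_e=\E_{v\in V_j}N_{e\otimes v}$, the set of $v\in V_j$ with $\ell_A(x,e\otimes v)\leq L$ then has density at least $q^{-L}$. This set is independent of $b_j$ and $Y_j$, so by (F2) it meets $b_j+Y_j$ with probability at least $1-q^{L-t}$. The probability of a failure for some $e$ is at most $2mt^mq^{-4K}\leq q^{-3K}$.

Suppose that there is no failure. Let $W_0$ be the span of the elements of $W$ of cost at most $L$, and let $Z_j=\F b_1\otimes\dots\otimes\F b_j\otimes Y_{j+1}\otimes\dots\otimes Y_m$. The space $Z_j$ is spanned by the tensors $e\otimes b_j$. Each of these equals $e\otimes(b_j+y)-e\otimes y$ for some $y\in Y_j$ with $e\otimes(b_j+y)\in W_0$. So $Z_j\subset Z_{j-1}+W_0$ for every $j$, and hence $b_I\in Y+W_0$. Together with (b), this gives (c) and proves the claim.

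By Markov's inequality, we can fix the vectors $y_i^a$ and a set $A_1\subset A_0$ with $|A_1|\geq|A_0|/2$ such that, for every $x\in A_1$, properties (a)--(c) hold with probability $1-O(q^{-3K})$ over $b$ and $b'$.

Fix $x\in A_1$ and define $\phi:B_I\to Y$ as follows. If $\ell_A(x,b_I)\leq K$, or if (c) fails, let $\phi(b_I)=0$. Otherwise let $\phi(b_I)$ be any $y$ as in (c). Whenever (c) holds, $b_I-\phi(b_I)$ has cost at most $M^5$. Let $Y_0$ be the span of the elements of $Y$ of cost at most $M^{25}$.

Given $i\in I$, the three tuples $b_I$, $b_I[b_i']$ and $b_I[b_i+b_i']$ are uniformly distributed, and the corresponding tensors lie in $W$. So with probability $1-O(q^{-3K})$, property (b) holds and
$$\phi(b_I[b_i+b_i'])-\phi(b_I)-\phi(b_I[b_i'])$$
is a linear combination of three elements of $W$ of cost at most $M^5$. It then belongs to $Y_0$. The same argument applies to $\phi(b_I[\lambda b_i])-\lambda\phi(b_I)$ for each $\lambda\neq0$. By Lemma \ref{test}, the reduction of $\phi$ modulo $Y_0$ agrees with a multilinear map outside a set of density $O(q^{-3K})$. Let $\pi_x:V_I\to Y$ be a linear lift of this map, with image in a complement of $Y_0$.

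Outside a set of $b$ of density $O(q^{-3K})\leq q^{-2K}$, properties (a)--(c) hold for some $b'$, and $\pi_xb_I-\phi(b_I)\in Y_0$. For such $b$, the tensor $b_I-\pi_xb_I$ is in the span of the elements of $W$ of cost at most $M^{25}$. So (i) and (ii) hold with $K_1=M^{125}$. If moreover $\ell_A(x,b_I)\leq K$, then $\pi_xb_I\in Y_0$, which forces $\pi_xb_I=0$.
\end{proof}

\subsection{The proof of Lemma \ref{mainlemma}}

Fix the objects given by Lemma \ref{local}. For a subspace $U\subset Y$, partition $A_1$ into \emph{$U$-classes}, where $x$ and $x'$ are in the same class if $\im(\pi_x-\pi_{x'})\subset U$. We write $\ell_U(x,\cdot)$ for the cost at $x$ with respect to the $U$-class containing $x$. Call a pair $(x,x')$ \emph{$U$-exact} if $\im(\pi_x-\pi_{x'})=U$. Given a walk $P$, the \emph{weight} of a set of pairs is the sum of $P(x,x')$ over that set.

The next lemma finds a partition that keeps almost all the relevant costs low, and has many exact pairs.

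\begin{lemma}\label{glue}
There exist $K_1\leq K_2\leq K^{O(1)}$, a subspace $U\subset Y$, a set $E\subset A_1$ and a walk $P$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For every $x\in E$, the following holds for all $b\in B$ outside a set of density $q^{-2K}$. If $w$ is one of the tensors $b_J$ $(J\subsetneq[d])$ or $b_I-\pi_xb_I$, and $\ell_A(x,w)\leq K_1$, then $\ell_U(x,w)\leq K_2$.
\item The $U$-exact pairs in $E\times E$ have weight at least $q^{-K_2}|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall specify $K_2$ at the end, and none of the bounds written as $K^{O(1)}$ before that point depends on it. For $x\in A_1$ and a subspace $U\subset Y$, let $B(x,U)$ be the set of $b\in B$ for which the implication in (1) fails for some $w$. Call $U$ \emph{unsafe} for $x$ if $B(x,U)$ has density greater than $q^{-2K}$.

Put $s=\lceil K_1^2+2K+1\rceil$. View $B$ as the vector space $V_1\oplus\dots\oplus V_d$, choose $c^0,\dots,c^s\in B$ at random, and let $\Omega=c^0+\spn(c^1,\dots,c^s)\subset B$. There are at most $q^{K_1^2}$ subspaces of $Y$. By (F2), for each $x$ there is a probability of at least $1/2$ that $\Omega$ meets $B(x,U)$ for every $U$ that is unsafe for $x$. Fix $c^0,\dots,c^s$ such that this holds for at least half of the points $x\in A_1$.

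For $J\subsetneq[d]$, let $W_J=\bigotimes_{i\in J}\spn(c_i^0,\dots,c_i^s)$, except that for $J=I$ we add $Y$ to this space. These spaces have dimension $K^{O(1)}$, and they contain all the tensors that appear in (1) when $b\in\Omega$. For each $x$ and $J$, choose a basis for the span of $\{w\in W_J:\ell_A(x,w)\leq K_1\}$ from within this set. In total there are $q^{K^{O(1)}}$ possibilities for these bases. So there is a set $F\subset A_1$ with $|F|\geq q^{-K^{O(1)}}|A|$ whose points all have the property from the previous paragraph and all have the same bases.

Let $w_1,\dots,w_n$ list the elements of these bases, let $\cW$ be the union over $J$ of their spans, and put $P=N_{w_1}\cdots N_{w_n}$. Then $n$ and $\log|\cW|$ are $K^{O(1)}$, and by (\ref{domination}) we have $N_w\succeq P$ for every $w\in\cW$. Lemma \ref{prune} shows that $F\times F$ has weight at least $q^{-K^{O(1)}}|A|$. By the pigeonhole principle, there is a subspace $U\subset Y$ such that the $U$-exact pairs in $F\times F$ have weight at least $\theta|A|$, where $\theta=q^{-K^{O(1)}}$. Define
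$$E=\{x\in F:\ell_U(x,w)\leq K_2\text{ for all }w\in\cW\}.$$
If $x\in E$, then $\Omega$ does not meet $B(x,U)$, so $U$ is not unsafe for $x$. This proves (1).

For each $w\in\cW$, apply Lemma \ref{product} to the relation $N_w\succeq P$ inside every $U$-class, with $K_2/6$ in place of $K$. It follows that all but at most $|\cW|q^{-K_2/6}|A|$ points $x\in F\setminus E$ have $\ell_U(x,P)>K_2/6$. The two points of an exact pair lie in the same class, and $P$ is symmetric and stochastic. Hence the exact pairs with at least one point in $F\setminus E$ have weight at most $2(|\cW|+1)q^{-K_2/6}|A|$. We now choose $K_2=K^{O(1)}$ large enough that this is at most $\theta|A|/2$. Then $\theta/2\geq q^{-K_2}$, and (2) follows.
\end{proof}

Fix $K_2$, $U$, $E$ and $P$ as in this lemma. We now use the exact pairs to show that the whole of $U$ has low cost.

\begin{lemma}\label{cheap}
There exist $K_2\leq K_3\leq K^{O(1)}$ and a set $E_1\subset E$ with $|E_1|\geq q^{-K_3}|A|$ such that $\ell_U(x,y)\leq K_3$ for all $x\in E_1$ and $y\in U$.
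\end{lemma}

\begin{proof}
Let $u=\dim U$. If $u=0$, we can take $E_1=E$, so assume that $u\geq1$. By Lemma \ref{local}(ii) and Lemma \ref{glue}(1), for each $x\in E$ the set
$$S_x=\{b\in B_I:\ell_U(x,b-\pi_xb)\leq K_2\}$$
has density at least $1-2q^{-2K}$.

Let $(x,x')\in E\times E$ be $U$-exact. For every proper subspace $U'\subset U$, the map $\pi_x-\pi_{x'}$ is non-zero modulo $U'$. By (F1), a random $b\in B_I$ therefore satisfies both $b\in S_x\cap S_{x'}$ and $(\pi_x-\pi_{x'})b\notin U'$ with probability at least $2^{-d}-4q^{-2K}\geq2^{-d-1}$. So with probability at least $2^{-(d+1)u}$, independent random $b^1,\dots,b^u\in B_I$ all lie in $S_x\cap S_{x'}$ and their images under $\pi_x-\pi_{x'}$ span $U$.

Fix $b^1,\dots,b^u$ by averaging over the exact pairs, and then fix the $2u$ values $\pi_xb^j,\pi_{x'}b^j\in Y$ by the pigeonhole principle. This gives fixed tensors $w_j=b^j-\pi_xb^j$ and $w_j'=b^j-\pi_{x'}b^j$ whose differences $w_j'-w_j$ span $U$. It also gives a set of exact pairs $(x,x')\in E\times E$, of weight at least $\theta|A|$ with $\theta=q^{-K^{O(1)}}$, for which
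$$\ell_U(x,w_j)\leq K_2\quad\text{and}\quad\ell_U(x',w_j')\leq K_2\qquad\text{for all }j.$$

Since $P$ is stochastic, there are at least $\theta|A|/2$ points $x$ such that the pairs in this set starting at $x$ have weight at least $\theta/2$. For such a point, $\ell_U(x,PN_{w_j'})\leq K_2+\log(2/\theta)$ for all $j$. By (\ref{domination}), every $y\in U$ satisfies
$$N_y\succeq\prod_{j\leq u}N_{w_j}\prod_{j\leq u}(PN_{w_j'}).$$
Apply Lemma \ref{product} to this relation for each $y\in U$ and inside each class, with $L=K_2+u+\log(4/\theta)$ in place of $K$. In total there are at most $q^{u-L}|A|\leq\theta|A|/4$ exceptional points. The remaining points, of which there are at least $\theta|A|/4$, have $\ell_U(x,y)\leq24u^2L$ for all $y\in U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlemma}]
Choose a $U$-class $A^*$ such that $E^*=E_1\cap A^*$ has size at least $q^{-K_3}|A^*|$. In this proof we write $\ell$ for $\ell_{A^*}$. Let $p:Y\to Y$ be a projection with kernel $U$. The map $\pi=p\pi_x$ is the same for all $x\in A^*$, and has rank at most $K_1$. Put $\Pi=(\id-\pi)\otimes\id$.

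For $J\subsetneq[d]$ and $w\in V_J$, let $N_w'$ be the operator with random step $\Pi(w\otimes b')$, where $b'\in B_{J^c}$ is uniform. Its eigenvalue at $T$ is that of $N_w$ at $T\circ\Pi$, so it is a walk. Set $K'=(4K_3)^5$.

\smallskip

\noindent\emph{Claim.} For each $b\in B$, the following hold for all but $O(q^{-4K_3})|A^*|$ points $x\in E^*$.
\begin{enumerate}[label=(\alph*)]
\item For every $J\subsetneq[d]$ with $\ell(x,b_J)\leq K_2$, if $I\not\subset J$ or $\pi b_I=0$, then $\ell(x,N'_{b_J})\leq K'$.
\item If $\ell(x,b_I-\pi_xb_I)\leq K_2$, then $\ell(x,N'_{b_I})\leq K'$.
\end{enumerate}

\noindent\emph{Proof of Claim.} If $I\subset J$ and $\pi b_I=0$, then $N'_{b_J}=N_{b_J}$ and (a) is trivial. If $I\not\subset J$, pick $i\in I\setminus J$ and extend $b_J$ at random to a tuple $e\in B_{[d]\setminus\{i\}}$. Then
$$N_{b_J}=\E_eQ_{V_i\otimes e}\qquad\text{and}\qquad N'_{b_J}=\E_eQ_{\Pi(V_i\otimes e)}.$$
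Both $V_i\otimes e$ and $\Pi(V_i\otimes e)$ lie in the space $Z_e=V_i\otimes e+Y\otimes e_{I^c}$, and the former has index at most $|Y|$ in it. So the walk $\tilde N=\E_eQ_{Z_e}$ satisfies $N'_{b_J}\succeq\tilde N$ and $\ell(x,\tilde N)\leq\ell(x,b_J)+\dim Y$. Now (a) follows from Lemma \ref{product}, with $4K_3$ in place of $K$.

For (b), note that $N'_{b_I}=N_{b_I-\pi b_I}$, and that $b_I-\pi b_I$ differs from $b_I-\pi_xb_I$ by an element of $U$. By Lemma \ref{cheap}, (b) holds whenever $x$ is $(Y+\F b_I,4K_3)$-regular in $A^*$. So Lemma \ref{regular} completes the proof of the claim.

\smallskip

By Markov's inequality, there is a set $E^{**}\subset E^*$ with $|E^{**}|\geq|E^*|/2$ such that, for each $x\in E^{**}$, statements (a) and (b) hold for all $b$ outside a set of density $q^{-2K}$. Combine this with Lemma \ref{local} and Lemma \ref{glue}(1), noting that $\pi_xb_I=0$ implies $\pi b_I=0$. For each $x\in E^{**}$, we find that all $b\in B$ outside a set of density $3q^{-2K}\leq q^{-K}$ have the following two properties.
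\begin{enumerate}[label=(\Alph*)]
\item $\ell(x,N'_{b_J})\leq K'$ for all $J\in\cJ\cup\{I\}$.
\item If $b\in R_A(x,K)$, then $\pi b_I=0$ and $\ell(x,N'_{b_J})\leq K'$ for all $J\subsetneq[d]$.
\end{enumerate}

Finally, choose a coset $z+\im\Pi$ which meets $A^*$ and in which $E^{**}$ contains a proportion at least $q^{-K_3}/2$ of the points of $A^*$. Define
$$A'=\{x\in G:z+\Pi x\in A^*\},\qquad A_0'=\{x\in G:z+\Pi x\in E^{**}\}.$$
Property (1) is immediate. All fibres of $\Pi$ have the same size, so $|A_0'|\geq q^{-K'}|A'|$. Moreover,
$$\ell_{A'}(x,b_J)=\ell(z+\Pi x,N'_{b_J})\qquad\text{for all }x\in A',\ b\in B\text{ and }J\subsetneq[d].$$
Therefore (A) shows that $(A_0',A')$ is $(\cJ\cup\{I\},K')$-good, and (B) gives property (2).
\end{proof}

\end{document}
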